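\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathcal{Q}}
\newcommand\QC{\mathcal{Q}_{\mathbb{C}}}
\newcommand\Ex{\mathbb{E}}
\newcommand\one{\mathbf{1}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\re{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title{Sharp Strichartz inequalities for quadratic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study when gaussians are extremisers for
$$
\|Ef\|_{L^q(\R^{d+n})}\leq C\|f\|_{L^2(\R^d)},\qquad q=2+\tfrac{4n}{d},
$$
where $E$ is the Fourier extension operator of a quadratic manifold of dimension $d$ and codimension $n$. For even $q$ we prove that a gaussian built from the quadratic forms of the manifold is an extremiser if and only if these forms make up, in suitable coordinates, a balanced Jordan algebra. For $q=4$ no restriction on the gaussian is needed. We list the resulting manifolds, which occur in every dimension, and find the best constant and all extremisers for each. Using the Brascamp--Lieb inequality we do the same for the complex parabola and the complex Veronese manifolds. It follows that for $d=2$ the saddle is the only quadratic manifold, in any codimension, for which the inequality holds and gaussians are not extremisers.
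\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Our aim is to identify the quadratic manifolds, of arbitrary codimension, whose Strichartz inequality is extremised by gaussians. We first describe the case of surfaces, where the answer is complete and easily stated.

Let $\Q$ be an $n$-dimensional subspace of the space $\Sym(d)$ of real symmetric $d\times d$ matrices, $n\geq1$, and let
$$
Ef(x,T)=(2\pi)^{-d/2}\int_{\R^d}e^{i(x\cdot\xi+\frac12T\xi\cdot\xi)}f(\xi)\,d\xi,\qquad (x,T)\in\R^d\times\Q .
$$
This is the extension operator for the graph of $n$ quadratic forms, or equivalently a Schr\"odinger evolution with $n$ time variables. By scaling, an inequality
\begin{equation}\label{str}
\|Ef\|_{L^q(\R^d\times\Q)}^q\leq \mathbf{C}_\Q\|f\|_{L^2(\R^d)}^q
\end{equation}
is possible only for $q=2+4n/d$, and $q$ will have this value throughout. We write $\mathbf{C}_\Q\in(0,\infty]$ for the best constant, and call a nonzero $f$ attaining it an extremiser. A \emph{gaussian with matrix $A$} is a function $e^{-\frac12A\xi\cdot\xi+b\cdot\xi+c}$, where $A$ is complex symmetric, $\re A$ is positive definite, $b\in\C^d$ and $c\in\C$.

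For $f\in L^2(\R^2)$ put
$$
u(x,t_1,t_2,t_3)=\frac1{2\pi}\int_{\R^2}e^{i(x\cdot\xi+\frac12(t_1\xi_1^2+2t_2\xi_1\xi_2+t_3\xi_2^2))}f(\xi)\,d\xi
$$
and $v(x,t_1,t_2)=u(x,t_1,t_2,-t_1)$. These correspond to the Veronese surface in $\R^5$ and to the complex parabola $\{(z,z^2)\}$ in $\C^2$.

\begin{theorem}\label{thm:surfaces}
For nonzero $f\in L^2(\R^2)$,
\begin{align}
\|u\|_{L^8(\R^5)}&\leq(4\pi)^{-1/8}\|f\|_2,\label{ver2}\\
\|v\|_{L^6(\R^4)}&\leq(3\pi)^{-1/6}\|f\|_2.\label{cpar}
\end{align}
Equality holds in \eqref{ver2} exactly when $f$ is a gaussian. It holds in \eqref{cpar} exactly when $f$ is a gaussian with matrix $aI+iT$, where $a>0$ and $T$ is real and trace-free.
\end{theorem}

These are the two cases that were missing from the following picture.

\begin{theorem}\label{thm:dim2}
Suppose $d=2$ and $\mathbf{C}_\Q<\infty$. If $\Q$ is spanned by a single indefinite matrix, then no gaussian is an extremiser for \eqref{str}. In every other case extremisers exist, and all of them are gaussians.
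\end{theorem}

Let us place these statements in context. Without sharp constants the estimates are known; see Strichartz \cite{Str} for $n=1$, Gressman \cite{Gr} for Veronese manifolds, Bak and Ham \cite{BH} for complex curves, and the references there. For the paraboloid $\Q=\R I$ with $d=1,2$, Foschi \cite{Fo} and Hundertmark and Zharnitsky \cite{HZ} proved that the extremisers are gaussians, the constant for $d=2$ having been found by Ozawa and Tsutsumi \cite{OT}. For $d\geq3$ the same is conjectured in \cite{HZ}, and gaussians are known to be local extremisers \cite{GN}; see \cite{GNO} for a recent account. Christ and Quilodr\'an \cite{CQ} asked whether the two low-dimensional results are isolated, and showed that radial gaussians are not even critical points once $L^2$ is replaced by $L^p$. Carneiro, Oliveira and Sousa \cite{COS} showed that gaussians also fail for every hyperbolic paraboloid, which is the first assertion of Theorem \ref{thm:dim2}. To our knowledge $\mathbf{C}_\Q$ was previously known only for the paraboloids with $d=1,2$, and for their Cartesian powers, which follow by Minkowski's inequality.

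We shall see that these two paraboloids are the first members of infinite families, and that what they have in common is algebraic: $\Q$ is closed under squaring. Given this structure, the sharp inequality follows by passing to a linear $L^2$ problem for a tensor power of $f$, as in \cite{Fo}, \cite{HZ} and \cite{Ca}. This is how \eqref{ver2} is proved. The converse, that criticality of a gaussian forces the algebraic structure, rests on a trace argument.

Inequality \eqref{cpar} needs a different idea. The threefold convolution of the natural measure on the complex parabola is infinite everywhere, so the Cauchy--Schwarz argument of \cite{Fo} gives nothing. Instead, with $F=f\otimes f\otimes f$, we write
$$
\|v\|_6^6=c\int_G\langle F,F\circ R\rangle\,dR,
$$
where $G\cong\C\setminus\{0\}$ is the group of \emph{complex} rotations of $\C^3$ fixing $(1,1,1)$. Averages of this kind over compact groups appear in \cite{HZ} and \cite{BBCH}. Here $G$ is not compact, and decay in $R$ has to come from the tensor structure of $F$. Each $\langle F,F\circ R\rangle$ is a six-linear Brascamp--Lieb form, and it turns out that a single gaussian extremises all of these forms at once.

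\section{Results in higher dimensions}\label{sec:HD}

We now state the general results, of which Theorems \ref{thm:surfaces} and \ref{thm:dim2} are consequences.

\subsection*{Notation}
We give $\Sym(d)$ the inner product $\langle S,T\rangle=\tr(ST)$, and $\Q$ the induced Lebesgue measure. The orthogonal projection onto $\Q$ is $\Pi$, and $\QC=\Q+i\Q$. The dot product is extended bilinearly to $\C^d$. We put
$$
\sigma=\frac nd,\qquad\text{so that}\qquad q=2+4\sigma .
$$
When $q$ is an even integer we write $q=2m$; thus $m=2\sigma+1\geq2$.

A gaussian is \emph{adapted} to $\Q$ if its matrix lies in $\QC$. Adapted gaussians are the square-integrable restrictions to the manifold of exponentials of affine functions on $\R^{d+n}$. For the paraboloid they are the gaussians of \cite{Fo} and \cite{HZ}.

A nonzero $f\in L^2$ is a \emph{critical point} if $\mathbf{C}_\Q<\infty$ and
\begin{equation}\label{EL}
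\frac{1}{\|Ef\|_q^q}\int|Ef|^{q-2}\,\overline{Ef}\,Eh=\frac{1}{\|f\|_2^2}\int h\overline f\qquad\text{for all }h\in L^2(\R^d).
\end{equation}
This is the Euler--Lagrange equation of \eqref{str}, so extremisers are critical points.

We call $\Q$ a \emph{Jordan algebra} if $I\in\Q$ and $T^2\in\Q$ for all $T\in\Q$. It is \emph{balanced} if
$$
\sum_{\alpha=1}^nT_\alpha^2=\sigma I
$$
for an orthonormal basis $(T_\alpha)$ of $\Q$. The sum does not depend on the basis and has trace $n$, so the condition only asks that it be scalar. For a Jordan algebra we let $\Omega$ be the open cone of positive definite elements of $\Q$, and
$$
\gamma_\Q=\int_\Omega e^{-\tr\eta}\,d\eta<\infty .
$$
Finally, for any $\Q$,
\begin{equation}\label{Gdef}
\mathbf{G}_\Q=\pi^{-n}\Big(\frac2q\Big)^{d/2}\int_\Q\det(I+T^2)^{-\sigma}\,dT .
\end{equation}
By \eqref{modulus} below, this is the value of $\|Ef\|_q^q/\|f\|_2^q$ at $f=e^{-|\xi|^2/2}$.

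\subsection*{Statements of results in general dimensions}
Our main result is the following classification.

\begin{theorem}\label{thm:main}
Suppose that $q$ is an even integer and that $f$ is a gaussian with matrix $A$. If $q\geq6$, suppose also that $f$ is adapted. Then the following are equivalent.
\begin{enumerate}
\item[(i)] $f$ is an extremiser for \eqref{str}.
\item[(ii)] $f$ is a critical point.
\item[(iii)] $f$ is adapted and $(\re A)^{-1/2}\Q(\re A)^{-1/2}$ is a balanced Jordan algebra.
\end{enumerate}
\end{theorem}

It combines a sharp inequality with a rigidity statement. The latter does not need $q$ to be even.

\begin{theorem}\label{thm:jordan}
Suppose that $\Q$ is a balanced Jordan algebra and $q=2m$ is an even integer. Then
$$
\mathbf{C}_\Q=\mathbf{G}_\Q=\frac{1}{m^{d/2}\gamma_\Q},
$$
and the extremisers for \eqref{str} are exactly the adapted gaussians.
\end{theorem}

\begin{theorem}\label{thm:rigid}
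Suppose that a gaussian $f$ with matrix $A$ is a critical point, and that either $q=4$, or $q>3$ and $f$ is adapted. Then \textup{(iii)} of Theorem \ref{thm:main} holds.
\end{theorem}

For example, Theorem \ref{thm:jordan} applies in every dimension to the Veronese manifold $\{(\xi,\xi\xi^T)\}$. Here $\Q=\Sym(d)$, $q=2d+4$, every gaussian is an extremiser, and Siegel's gamma integral \cite[Chapter VII]{FK} gives
$$
\mathbf{C}_{\Sym(d)}=(d+2)^{-d/2}(2\pi)^{-d(d-1)/4}\prod_{j=2}^{d+1}\Gamma(j/2)^{-1}.
$$

The adaptedness hypothesis in Theorem \ref{thm:main} cannot be dropped for any even $q\geq6$. This is shown by the generalisation of \eqref{cpar} to the complex Veronese manifolds, which have no adapted gaussians at all.

\begin{theorem}\label{thm:complex}
Let $r\geq1$, identify $\R^{2r}$ with $\C^r$, and let $\Q$ consist of the forms $\re(\xi^TT\xi)$ with $T$ a complex symmetric $r\times r$ matrix, so that $q=2r+4$. Then $\mathbf{C}_\Q=\mathbf{G}_\Q<\infty$. The extremisers for \eqref{str} are exactly the functions
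\begin{equation}\label{cext}
\exp\big(-\xi^*P\xi+i\re(\xi^TT\xi)+\ell(\xi)\big),
\end{equation}
where $P$ is positive definite Hermitian, $T$ is complex symmetric, and $\ell:\R^{2r}\to\C$ is affine.
\end{theorem}

\begin{remark}
Two questions are not answered here. When $d\geq3$ and $q\geq6$ we do not classify the spaces $\Q$ having a non-adapted gaussian extremiser. When $q$ is not even we obtain only a necessary condition; in particular we do not prove the conjecture of \cite{HZ} for paraboloids with $d\geq3$.
\end{remark}

The manifolds singled out by Theorem \ref{thm:main} can be listed.

\begin{proposition}\label{prop:list}
Up to an orthogonal change of variables, the balanced Jordan algebras with $q$ even correspond to the following manifolds, and to Cartesian products of those among them having a common value of $q$.
\begin{enumerate}
\item[(a)] $\{(\xi,\xi\xi^T):\xi\in\R^{r\times k}\}$, where $k$ divides $r+1$. Here $q=2+2(r+1)/k$.
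\item[(b)] $\{(\xi,\xi\xi^*):\xi\in\C^{r\times k}\}$, where $k$ divides $r$. Here $q=2+2r/k$.
\item[(c)] $\{(\xi,|\xi|^2,P_0\xi\cdot\xi,\dots,P_6\xi\cdot\xi):\xi\in\R^{16}\}$, where $P_0,\dots,P_6$ are anticommuting symmetric involutions. Here $q=4$.
\end{enumerate}
\end{proposition}

The paraboloids of \cite{Fo} and \cite{HZ} are the cases $r=1$.

\section{Preliminaries regarding gaussians and tensor powers}\label{sec:prelim}

Both sides of \eqref{str} are unchanged if $f$ is translated, or multiplied by $e^{i(x_0\cdot\xi+\frac12T_0\xi\cdot\xi)}$ with $(x_0,T_0)\in\R^d\times\Q$. A translation, a modulation and a scalar factor reduce any gaussian to the case $b=0$, $c=0$, without changing its matrix. For $g\in GL(d,\R)$ we have
\begin{equation}\label{linear}
E_\Q(f\circ g^{-1})(x,T)=|\det g|\,E_{g^T\Q g}f(g^Tx,g^TTg),
\end{equation}
so extremisers and critical points for $\Q$ correspond to those for $g^T\Q g$. If $g^T\Q g=\Q$, and $J(g)$ is the absolute Jacobian of $T\mapsto g^TTg$ on $\Q$, then passing from $f$ to $f\circ g^{-1}$ multiplies $\|Ef\|_q^q/\|f\|_2^q$ by
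\begin{equation}\label{factor}
|\det g|^{2\sigma}/J(g).
\end{equation}

If $f=e^{-\frac12(I-iB)\xi\cdot\xi}$ with $B\in\Sym(d)$, then, with $S=T+B$ and $N=(I-iS)^{-1}$,
\begin{equation}\label{Egauss}
Ef(x,T)=(\det N)^{1/2}e^{-\frac12Nx\cdot x}.
\end{equation}
Since $\re N=(I+S^2)^{-1}$, the function $|Ef(\cdot,T)|^q$ is a multiple of the centred normal density with covariance $(I+S^2)/q$, and
\begin{equation}\label{modulus}
\int_{\R^d}|Ef(x,T)|^q\,dx=\Big(\frac{2\pi}q\Big)^{d/2}\det(I+S^2)^{-\sigma}.
\end{equation}

For the rest of this section $q=2m$ is even. We regard $F=f^{\otimes m}$ as a function of the matrix $\Xi$ with columns $\xi_1,\dots,\xi_m$. Let $\one=(1,\dots,1)^T\in\R^m$, fix $O\in O(m)$ with first column $\one/\sqrt m$, and write $\Xi O=(p,V)$, where $p\in\R^d$ and $V\in\R^{d\times(m-1)}$. Then $\sum\xi_j=\sqrt m\,p$ and $\Xi\Xi^T=pp^T+VV^T$. Put
$$
Q(V)=\Pi(VV^T).
$$
In both of our applications the push-forward of $dV$ under $Q$ will be absolutely continuous. For $f\in L^1\cap L^2$ we may then let $\Psi_F(p,\cdot)$ be the density of the push-forward of $F(p,V)\,dV$. We have $\Psi_F\in L^1(\R^d\times\Q)$ and
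$$
(Ef)^m(x,T)=(2\pi)^{-dm/2}\iint e^{i(\sqrt m\,x\cdot p+\frac12\langle T,\eta+\Pi(pp^T)\rangle)}\Psi_F(p,\eta)\,d\eta\,dp .
$$
Translating in $\eta$ and using Plancherel's theorem together with $dm=d+2n$, we obtain
\begin{equation}\label{planch}
\|Ef\|_q^q=\pi^{-n}m^{-d/2}\|\Psi_F\|_{L^2(\R^d\times\Q)}^2,
\end{equation}
where either side is finite if the other is.

To identify extremisers we smooth them. Given a nonzero $f\in L^2$, let
$$
\phi=f*e^{-|\cdot|^2/2}.
$$
This is a nonzero real-analytic function in $L^2$. We fix an open ball on which $\phi$ does not vanish, and a smooth branch $\psi=\log\phi$ on that ball.

\begin{lemma}\label{lem:gauss}
\textup{(a)} If $\nabla^3\psi=0$, then $f$ is a gaussian with matrix $(A_0^{-1}-I)^{-1}$, where $A_0=-\nabla^2\psi$.

\textup{(b)} If $m\geq3$, and $F(\Xi R)=F(\Xi)$ almost everywhere for each $R\in SO(m)$ fixing $\one$, then $\nabla^3\psi=0$.
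\end{lemma}

\begin{proof}
(a) By analyticity $\phi$ is everywhere the exponential of a quadratic polynomial. Being in $L^2$, it is a gaussian with matrix $A_0$. Hence $\widehat f$, which is a multiple of $\widehat\phi\,e^{|\cdot|^2/2}$ and lies in $L^2$, is a gaussian with matrix $A_0^{-1}-I$.

(b) The continuous function $\phi^{\otimes m}=F*e^{-|\Xi|^2/2}$ has the same invariance as $F$. Let $w=(2,-1,-1,0,\dots,0)^T$. As $m\geq3$, some $R\in SO(m)$ fixes $\one$ and sends $w$ to $-w$. Taking $\Xi=\xi\one^T+yw^T$, we see that $\sum_j\psi(\xi+w_jy)$ is an even function of small $y$. Its cubic Taylor term therefore vanishes, and $\sum_jw_j^3=6\neq0$.
\end{proof}

\section{Proof of Theorems \ref{thm:jordan} and \ref{thm:complex}}\label{sec:sharp}

\subsection{Proof of Theorem \ref{thm:jordan}}
We use two facts about Jordan algebras, Lemmas \ref{lem:push} and \ref{lem:cubic}, which are proved in the appendix. By the first, $Q$ pushes $dV$ forward to $\kappa1_\Omega\,d\eta$, where $\kappa=\pi^n/\gamma_\Q$.

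Let $\mathcal P$ be the orthogonal projection of $L^2(\R^{d\times m})$ onto the functions of $(p,Q(V))$. It is a conditional expectation, so for $f\in L^1\cap L^2$ we have $\mathcal PF=\kappa^{-1}\Psi_F(p,Q(V))$ and $\|\mathcal PF\|_2^2=\kappa^{-1}\|\Psi_F\|_2^2$. By \eqref{planch},
\begin{equation}\label{deficit}
\|Ef\|_q^q=\frac{\|\mathcal PF\|_2^2}{m^{d/2}\gamma_\Q}=\frac{\|f\|_2^q-\|F-\mathcal PF\|_2^2}{m^{d/2}\gamma_\Q}.
\end{equation}
Thus $E$ is bounded from $L^2$ to $L^q$, and \eqref{deficit} extends to all $f\in L^2$ by continuity. If $f$ is an adapted gaussian with matrix $A$, then $F$ is a function of $p$ multiplied by $e^{-\frac12\tr(AQ(V))}$, so $F=\mathcal PF$. This gives the value of $\mathbf{C}_\Q$, and shows that the extremisers are the nonzero $f$ with $F=\mathcal PF$.

Let $f$ be such a function. We claim that
\begin{equation}\label{hess}
\nabla^2\psi(\xi)\in\QC
\end{equation}
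throughout the ball on which $\psi$ is defined. Fix $\xi$ in this ball and a unit vector $w\perp\one$. For $H\in L^2(\R^{d\times m})$ let $L(H)$ be the Hessian at $y=0$ of
$$
y\mapsto(H*e^{-|\Xi|^2/2})(\xi\one^T+yw^T).
$$
Then $L$ is linear and continuous on $L^2$. By uniqueness for the Laplace transform, the functions $H=\chi(p)e^{-\frac12\tr(AVV^T)}$, with $\chi\in L^2$ and $A\in\Omega$, span a dense subspace of the range of $\mathcal P$. At $\Xi=\xi\one^T+yw^T$ we have $p=\sqrt m\,\xi$ and $VV^T=yy^T$. So for such $H$ the matrix $L(H)$ is a scalar multiple of $A(I+A)^{-1}$, which belongs to $\Q$. It follows that $L(F)\in\QC$. On the other hand $L(F)$ is the Hessian at $y=0$ of $\prod_j\phi(\xi+w_jy)$, and this equals $\phi(\xi)^m\nabla^2\psi(\xi)$ because $\sum w_j=0$ and $\sum w_j^2=1$. This proves \eqref{hess}.

Next, $\nabla^3\psi=0$. For $m\geq3$ this is Lemma \ref{lem:gauss}(b), since rotations fixing $\one$ preserve $p$ and $VV^T$. For $m=2$ we have $\sigma=\frac12$. Differentiating \eqref{hess} shows that the real and imaginary parts of the cubic Taylor term of $\psi$ at any point have all their Hessians in $\Q$. They vanish by Lemma \ref{lem:cubic}.

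By Lemma \ref{lem:gauss}(a), $f$ is a gaussian with matrix $(A_0^{-1}-I)^{-1}$, where $A_0\in\QC$. Since $\QC$ contains the inverses of its invertible elements (see the appendix), $f$ is adapted. \qed

\subsection{Proof of Theorem \ref{thm:complex}}
Now $n=r(r+1)$, $2\sigma=r+1$ and $m=r+2$. In this subsection $\Xi$ and $V$ are viewed as complex matrices, of sizes $r\times m$ and $r\times(r+1)$. Up to a fixed real-linear isomorphism, $Q(V)$ is then the complex symmetric matrix $VV^T$.

We use the geometric Brascamp--Lieb inequality of Ball \cite{Ba} and Barthe \cite{Bar}; see also \cite{BCCT}. It states that if $B_j$ are linear maps from a euclidean space to euclidean spaces, with $B_jB_j^*=I$ and $\sum_jc_jB_j^*B_j=I$ for some $c_j>0$, then
\begin{equation}\label{BL}
\int\prod_j(h_j\circ B_j)^{c_j}\leq\prod_j\Big(\int h_j\Big)^{c_j}
\end{equation}
for all nonnegative integrable $h_j$. Write $F_R(\Xi)=F(\Xi R)$.

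\begin{proposition}\label{prop:BL}
Let $R$ be a complex $m\times m$ matrix with $RR^T=I$, and let $M=\frac12(I+RR^*)$. Then for all $f\in L^2(\C^r)$,
$$
\int|F||F_R|\,d\Xi\leq(\det M)^{-r}\|f\|_2^{2m},
$$
with equality for $f=e^{-|\xi|^2/2}$.
\end{proposition}

\begin{proof}
Let $a$ run over the $2m$ vectors $e_1,\dots,e_m,Re_1,\dots,Re_m$. The integrand is $\prod_a|f(\Xi a)|$, and $M=\frac12\sum_aaa^*$. The key point is that
\begin{equation}\label{unit}
a^*M^{-1}a=1\qquad\text{for every such }a.
\end{equation}
Indeed, $K=RR^*$ is a product of complex orthogonal matrices, so $K^T=K^{-1}$ and
$$
M^{-1}+(M^{-1})^T=2(I+K)^{-1}+2(I+K^{-1})^{-1}=2I .
$$
Hence the diagonal entries of $M^{-1}$ equal $1$. The same argument with $R^{-1}$ in place of $R$ applies to $R^*M^{-1}R=2(I+R^{-1}(R^{-1})^*)^{-1}$, and \eqref{unit} follows.

The substitution $\Xi=\Xi'M^{-1/2}$ has real Jacobian $(\det M)^{-r}$. The vectors $a'=M^{-1/2}a$ have unit length by \eqref{unit}, and $\frac12\sum a'a'^*=I$. So the maps $\Xi'\mapsto\Xi'a'$ satisfy the hypotheses of \eqref{BL} with all $c_j=\frac12$, and we take $h_j=|f|^2$. For $f=e^{-|\xi|^2/2}$ the new integrand is $e^{-|\Xi'|^2}$, whose integral is $\|f\|_2^{2m}$.
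\end{proof}

Let $G$ be the group of $R\in SO(m,\C)$ fixing $\one$. It fixes $p$, and acts on $V$ by right multiplication as the unimodular group $SO(r+1,\C)$.

\begin{lemma}\label{lem:haar}
For a suitable Haar measure on $G$ and all measurable $\Phi\geq0$,
$$
\int\Phi(V)\,dV=\int\!\!\int_G\Phi(V_\eta R)\,dR\,d\eta .
$$
Here $\eta$ runs over the invertible complex symmetric $r\times r$ matrices, and $V_\eta$ is any solution of $VV^T=\eta$.
\end{lemma}

\begin{proof}
The open set $\mathcal O=\{V:\det VV^T\neq0\}$ has full measure. If $VV^T=I$, there is exactly one way to add a row to $V$ so as to obtain an element of $SO(r+1,\C)$. Every invertible $\eta$ has the form $gg^T$ with $g\in GL(r,\C)$, and locally $g$ can be chosen to depend continuously on $\eta$. Hence $G$ acts simply transitively on each fibre of $V\mapsto VV^T$ in $\mathcal O$, the group $GL(r,\C)\times G$ acts transitively on $\mathcal O$, and the right-hand side defines a Radon measure on $\mathcal O$.

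Both measures are invariant under $G$. Under $V\mapsto gV$ both are scaled by $|\det_\C g|^{2(r+1)}$, since this is also the Jacobian of $\eta\mapsto g\eta g^T$. After multiplication by $|\det VV^T|^{-(r+1)}$ they become invariant Radon measures on a homogeneous space, and so are proportional.
\end{proof}

Let $f\in L^1\cap L^2$. By Lemma \ref{lem:haar}, $\Psi_F(p,\eta)$ is a constant multiple of $\int_GF(p,V_\eta R)\,dR$. Inserting this in \eqref{planch} and using the lemma again gives
\begin{equation}\label{average}
\|Ef\|_q^q=c_r\int_G\int F\,\overline{F_R}\,d\Xi\,dR
\end{equation}
with $c_r>0$, provided that $f\geq0$ or the double integral converges absolutely. Taking $f=e^{-|\xi|^2/2}$ shows that
$$
\mathbf{G}_\Q=c_r\int_G(\det M)^{-r}\,dR .
$$

This number is finite. If $T$ has singular values $s_1,\dots,s_r$, then the real form $\re(\xi^TT\xi)$ has eigenvalues $\pm s_j$. The Takagi factorisation $T=U\operatorname{diag}(s_j)U^T$, with $U$ unitary, has Jacobian proportional to $\prod_js_j\prod_{i<j}|s_i^2-s_j^2|$ (see \cite{Hua}), which is at most $\prod_js_j(1+s_j^2)^{r-1}$. So the integral in \eqref{Gdef} is at most a constant multiple of
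$$
\Big(\int_0^\infty s(1+s^2)^{r-1}(1+s^2)^{-(r+1)}\,ds\Big)^r<\infty .
$$

By Proposition \ref{prop:BL}, the integral in \eqref{average} is therefore absolutely convergent, and $\|Ef\|_q^q\leq\mathbf{G}_\Q\|f\|_2^q$. Both this inequality and \eqref{average} extend to $f\in L^2$ by density and dominated convergence. Thus $\mathbf{C}_\Q=\mathbf{G}_\Q$. The factor \eqref{factor} equals $1$ for complex-linear $g$, so the symmetries of Section \ref{sec:prelim} show that all the functions \eqref{cext} are extremisers.

Conversely, let $f$ be an extremiser. Then
\begin{equation}\label{equal}
\int F\,\overline{F_R}\,d\Xi=\int|F||F_R|\,d\Xi=(\det M)^{-r}\|f\|_2^{2m}
\end{equation}
for almost every $R\in G$, and hence for every $R\in G$ by continuity. For real $R$ we have $M=I$, and \eqref{equal} says that $F_R=F$. So $f$ is a gaussian by Lemma \ref{lem:gauss}.

A real quadratic form on $\C^r$ is the sum of a Hermitian form and the real part of a complex quadratic form. If it is positive definite then so is its Hermitian part. Using the symmetries and the Takagi factorisation, we may therefore assume that
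$$
f(\xi)=\exp\Big(-\tfrac12|\xi|^2-\tfrac12\re\sum_{l=1}^r\beta_l\xi_l^2+i\xi^*H\xi\Big),
$$
where $\xi_l$ now denotes the $l$th coordinate of $\xi$, $0\leq\beta_l<1$, and $H$ is Hermitian. It remains to show that all $\beta_l$ and $H$ vanish.

Choose real orthonormal vectors $w_1,w_2\perp\one$ and put $e=(w_1+iw_2)/\sqrt2$. Let $R$ send $e$ to $2e$ and $\bar e$ to $\bar e/2$, and fix the orthogonal complement of these two vectors. Then $R\in G$, and $M$ has eigenvalues $\frac52$ and $\frac58$ on $e$ and $\bar e$, so that $\det M=\mu:=\frac{25}{16}$. The integral of $|F||F_R|$ factorises over the rows $z$ of $\Xi$. In the unitary coordinates $\zeta=ze$ and $\zeta'=z\bar e$, the part of $zz^T$ involving $\zeta,\zeta'$ is $2\zeta\zeta'$, and the remaining coordinates are unaffected by $R$. Since
$$
\int_{\C^2}e^{-\lambda|\zeta|^2-\lambda'|\zeta'|^2-2\beta\re(\zeta\zeta')}\,d\zeta\,d\zeta'=\frac{\pi^2}{\lambda\lambda'-\beta^2},
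$$
comparison with the case $R=I$ gives
$$
\int|F||F_R|\,d\Xi=\|f\|_2^{2m}\prod_{l=1}^r\frac{1-\beta_l^2}{\mu-\beta_l^2}.
$$
Each factor is at most $1/\mu$, with equality only if $\beta_l=0$. So all $\beta_l$ vanish by \eqref{equal}.

Finally, \eqref{equal} forces $F\overline{F_R}>0$. The phase $\tr(H\Xi(I-RR^*)\Xi^*)$ of this function is continuous and vanishes at $\Xi=0$, so it vanishes identically. Taking $\Xi=\xi e^*$ gives $\xi^*H\xi=0$ for all $\xi$, that is, $H=0$. \qed

\section{Proof of Theorems \ref{thm:rigid} and \ref{thm:main}}\label{sec:rigid}

The Euler--Lagrange equation will tell us that certain moments of a random unitary matrix vanish. From this we build a nonnegative operator on $\Sym(d)$ which is the identity on $\Q$ and has trace $n=\dim\Q$. It must then be the projection onto $\Q$, and this is what forces the algebraic structure.

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
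By \eqref{linear} and the other symmetries we may assume that $f=e^{-\frac12(I-iB)\xi\cdot\xi}$ with $B\in\Sym(d)$. If $f$ is adapted then $I,B\in\Q$, and we may further assume that $B=0$. Thus $\sigma>\frac14$, and
\begin{equation}\label{cases}
\text{either}\quad\sigma=\tfrac12,\qquad\text{or}\quad I\in\Q\text{ and }B=0 .
\end{equation}
We must show that $\Q$ is a balanced Jordan algebra containing $B$.

By \eqref{modulus}, $\rho(S)=\det(I+S^2)^{-\sigma}$ is integrable on the affine space $\Q+B$. Let $\Ex$ denote expectation with respect to the probability measure proportional to $\rho(S)\,dS$. With $N=(I-iS)^{-1}$, put
$$
W=2N-I=(I+iS)(I-iS)^{-1}=X+iY .
$$
Here $X=(I-S^2)(I+S^2)^{-1}$ and $Y=2S(I+S^2)^{-1}$ are commuting real symmetric matrices with $X^2+Y^2=I$.

\smallskip
\emph{Step 1: vanishing moments.} For $z\in\R^d$ take $h=e^{z\cdot\xi-|z|^2/4}f$ in \eqref{EL}. As $|f|^2=e^{-|\xi|^2}$, the right-hand side equals $1$. Also $Eh(x,T)=e^{-|z|^2/4}Ef(x-iz,T)$, so by \eqref{Egauss},
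$$
\frac{Eh}{Ef}=\exp\big(ix\cdot Nz+\tfrac14Wz\cdot z\big).
$$
The mean of $e^{ix\cdot Nz}$ for the centred normal law with covariance $(I+S^2)/q$ is $e^{-Wz\cdot z/(2q)}$, because
\begin{equation}\label{NWN}
N(I+S^2)N=W .
\end{equation}
Thus \eqref{EL} becomes
$$
\Ex\exp\Big(\frac{q-2}{4q}\,Wz\cdot z\Big)=1\qquad\text{for all }z\in\R^d .
$$
As $W$ is bounded we may expand in $z$. The terms of degree two give $\Ex W=0$. Those of degree four give, after polarisation,
$$
\Ex[W_{ab}W_{cd}+W_{ac}W_{bd}+W_{ad}W_{bc}]=0 .
$$
Contracting in the last two indices,
\begin{equation}\label{moment}
\Ex[WTW]=-\tfrac12\,\Ex[\tr(TW)\,W]\qquad\text{for all }T\in\Sym(d).
\end{equation}

\smallskip
\emph{Step 2: translations.} Let $\partial_T$ denote the derivative in $S$ in the direction $T\in\Q$. Then
\begin{equation}\label{derivs}
\partial_T\rho=-\sigma\langle T,Y\rangle\rho,\qquad \partial_TW=2iNTN=\tfrac i2(I+W)T(I+W).
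\end{equation}
Both $\rho W$ and $\partial_T(\rho W)$ are integrable, so the latter has integral zero. Since $\Ex W=0$, this reads
\begin{equation}\label{ibp}
\tfrac i2\big(T+\Ex[WTW]\big)=\sigma\,\Ex[\langle T,Y\rangle W]\qquad\text{for all }T\in\Q .
\end{equation}
Define an operator $\mathcal K$ on $\Sym(d)$ by
$$
\mathcal KZ=\tfrac12\,\Ex[\langle Z,X\rangle X]+\big(2\sigma-\tfrac12\big)\Ex[\langle Z,Y\rangle Y].
$$
It is self-adjoint and nonnegative, as $\sigma>\frac14$. Inserting \eqref{moment} in \eqref{ibp} and taking imaginary parts gives
$$
\tfrac12T-\tfrac14\,\Ex[\langle T,X\rangle X-\langle T,Y\rangle Y]=\sigma\,\Ex[\langle T,Y\rangle Y],
$$
that is,
\begin{equation}\label{fix}
\mathcal KT=T\qquad\text{for all }T\in\Q .
\end{equation}

\smallskip
\emph{Step 3: dilations.} We claim that
\begin{equation}\label{W2}
(2\sigma-1)\,\Ex[W^2]=0 .
\end{equation}
By \eqref{cases} we may assume that $I\in\Q$ and $B=0$. Take $T=S$ in \eqref{derivs}. Since $SY=I-X$, $n=\sigma d$ and $2iSN^2=\frac12(W^2-I)$, we get
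$$
(n+\partial_S)(\rho W)=\rho\,\big(\sigma(\tr X)W+\tfrac12(W^2-I)\big).
$$
Each entry of the left-hand side is the divergence of the radial field $S$ multiplied by an entry of $\rho W$. Its integral is zero, as one sees by inserting a smooth cutoff $\chi(\varepsilon S)$ and using the integrability of $\rho$. Hence
$$
\tfrac12\,\Ex[W^2-I]+\sigma\,\Ex[(\tr X)W]=0 .
$$
On the other hand, \eqref{ibp} with $T=I$ says that
$$
\tfrac12\,\Ex[W^2+I]+\sigma\,\Ex[i(\tr Y)W]=0 .
$$
Adding gives $\Ex[W^2]+\sigma\,\Ex[(\tr W)W]=0$, and \eqref{W2} follows from \eqref{moment} with $T=I$.

\smallskip
\emph{Step 4: the trace.} For any orthonormal basis $(Z_\beta)$ of $\Sym(d)$, the real part of \eqref{W2} gives
\begin{equation}\label{ptrace}
\sum_\beta Z_\beta\,\mathcal K(Z_\beta)=\tfrac12\,\Ex[X^2]+\big(2\sigma-\tfrac12\big)\Ex[Y^2]=\sigma I-\big(\sigma-\tfrac12\big)\Ex[X^2-Y^2]=\sigma I .
\end{equation}
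Taking the matrix trace, we find that the operator $\mathcal K$ has trace $\sigma d=n$. It is nonnegative, and by \eqref{fix} it is the identity on the $n$-dimensional space $\Q$. Therefore $\mathcal K=\Pi$. In particular \eqref{ptrace} becomes $\sum_\alpha T_\alpha^2=\sigma I$, which is the balance condition.

If $Z\perp\Q$ then $\langle\mathcal KZ,Z\rangle=0$, so $\langle Z,X\rangle=\langle Z,Y\rangle=0$ almost surely. By continuity,
$$
W\in\QC\qquad\text{for every }S\in\Q+B .
$$
Differentiating this with \eqref{derivs}, we see that the injective map $Z\mapsto NZN$ sends $\QC$ into, and hence onto, $\QC$. By \eqref{NWN}, $I+S^2\in\Q$ for every $S\in\Q+B$. Setting $S=B+tT$ and comparing powers of $t$ yields
$$
I+B^2\in\Q,\qquad BT+TB\in\Q,\qquad T^2\in\Q\qquad\text{for all }T\in\Q .
$$
By polarisation of the last relation, $\Q$ contains all positive powers of its elements. Applying the Cayley--Hamilton theorem to the invertible element $I+B^2$ gives $I\in\Q$. The second relation with $T=I$ then gives $B\in\Q$.
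\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (i) implies (ii), and (ii) implies (iii) by Theorem \ref{thm:rigid}. That (iii) implies (i) follows from Theorem \ref{thm:jordan} and \eqref{linear} with $g=(\re A)^{-1/2}$.
\end{proof}

It remains to deduce the statements about surfaces.

\begin{proof}[Proof of Theorem \ref{thm:surfaces}]
Apply Theorem \ref{thm:jordan} with $\Q=\Sym(2)$, and Theorem \ref{thm:complex} with $r=1$. The constants are given by \eqref{Gdef} with $dT$ replaced by $dt$. In the first case, writing the eigenvalues of $T$ as $\tan\theta_1>\tan\theta_2$, the integral is
$$
\pi\int_{-\pi/2<\theta_2<\theta_1<\pi/2}\sin(\theta_1-\theta_2)\,d\theta_1d\theta_2=\pi^2,
$$
which gives $\pi^{-3}\cdot\frac14\cdot\pi^2=\frac1{4\pi}$. In the second it is $\int_{\R^2}(1+|t|^2)^{-2}dt=\pi$, which gives $\pi^{-2}\cdot\frac13\cdot\pi=\frac1{3\pi}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim2}]
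We classify $\Q$ up to congruence by applying Sylvester's law of inertia to $\Q$ if $n=1$, and to $\Q^\perp$ if $n=2$. The possible spanning sets of forms are
\begin{gather*}
\{\xi_1^2\},\qquad\{\xi_1\xi_2\},\qquad\{|\xi|^2\},\\
\{\xi_1^2,\ \xi_1\xi_2\},\qquad\{\xi_1^2-\xi_2^2,\ \xi_1\xi_2\},\qquad\{\xi_1^2,\ \xi_2^2\},
\end{gather*}
together with all of $\Sym(2)$. For the first set in each row, the factor \eqref{factor} equals $\lambda$ when $g=\operatorname{diag}(1,\lambda)$ with $\lambda>0$, so $\mathbf{C}_\Q=\infty$. For $\{\xi_1\xi_2\}$ we have $q=4$ and there is no adapted gaussian, so Theorem \ref{thm:main} shows that no gaussian is an extremiser. The middle set of the second row is covered by Theorem \ref{thm:complex}. The three remaining spaces are balanced Jordan algebras with $q=4,6,8$, and Theorem \ref{thm:jordan} applies.
\end{proof}

\section{Appendix on Jordan algebras}\label{sec:app}

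Let $\Q$ be a Jordan algebra. By polarisation, $\Q$ and $\QC$ are closed under $S\circ T=\frac12(ST+TS)$. They therefore contain all polynomials in any one of their elements. In particular $\QC$ contains the inverses of its invertible elements, and $\Q$ contains every real function of each of its elements, including the spectral projections. Moreover $TST=2T\circ(T\circ S)-T^2\circ S$ lies in $\Q$ whenever $S,T\in\Q$.

Our first lemma is an instance of the theory of Wishart measures on symmetric cones; see \cite[Chapter XVI]{FK}. We give a direct proof.

\begin{lemma}\label{lem:push}
Suppose that $\Q$ is a balanced Jordan algebra and $q=2m$ is even. Then $Q(V)=\Pi(VV^T)$ pushes Lebesgue measure on $\R^{d\times(m-1)}$ forward to $\pi^n\gamma_\Q^{-1}1_\Omega\,d\eta$.
\end{lemma}

\begin{proof}
Let $A\in\Omega$ and $T=\log A\in\Q$. The map $\eta\mapsto A^{1/2}\eta A^{1/2}$ on $\Q$ is a bijection of $\Omega$, and is the exponential of $\eta\mapsto T\circ\eta$. The latter map has trace $\sum_\alpha\tr(TT_\alpha^2)=\sigma\tr T$, so the former has determinant $(\det A)^\sigma$. Consequently
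$$
\int_\Omega e^{-\langle A,\eta\rangle}\,d\eta=\gamma_\Q(\det A)^{-\sigma}.
$$
Since $m-1=2\sigma$, we also have
$$
\int e^{-\langle A,Q(V)\rangle}\,dV=\int e^{-\tr(V^TAV)}\,dV=\pi^n(\det A)^{-\sigma}.
$$
The two measures in the statement thus have the same finite Laplace transform on the open set $\Omega$, and so are equal.
\end{proof}

\begin{lemma}\label{lem:cubic}
Suppose that $\Q$ is a balanced Jordan algebra with $\sigma<1$. If $C$ is a real cubic form on $\R^d$ with $\nabla^2C(z)\in\Q$ for all $z$, then $C=0$.
\end{lemma}

\begin{proof}
Otherwise $C$ attains a maximum $\lambda>0$ on the unit sphere, at $z$ say. Then $\nabla C(z)=3\lambda z$, and so $\nabla^2C(z)z=6\lambda z$ by Euler's identity. The second-order condition at the maximum gives $\nabla^2C(z)\leq3\lambda$ on $z^\perp$. Hence $6\lambda$ is a simple eigenvalue of $\nabla^2C(z)$, and the spectral projection $zz^T$ lies in $\Q$. Taking it as the first element of an orthonormal basis $(T_\alpha)$ gives $\sigma=\sum_\alpha|T_\alpha z|^2\geq1$, a contradiction.
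\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:list}]
We use the classification of Jordan, von Neumann and Wigner \cite{JNW}, in the form for algebras of symmetric matrices given by Jensen \cite{Je}. Up to orthogonal conjugation, a Jordan algebra is a block-diagonal direct sum of algebras of the following types:
\begin{itemize}
\item the Hermitian $r\times r$ matrices over $\mathbb F=\R$, $\C$ or $\mathbb H$, acting on $\mathbb F^{r\times k}$;
\item the span of $I$ and anticommuting symmetric involutions $P_0,\dots,P_l$ on $\R^d$, where $l\geq1$.
\end{itemize}
The second type exists exactly when $d=2k\delta(l)$ for an integer $k\geq1$, where $\delta(1),\dots,\delta(8)$ are $1,2,4,4,8,8,8,8$ and $\delta(l+8)=16\delta(l)$; see \cite{FKM}.

Each such block is balanced. For the first type, $\sum T_\alpha^2$ commutes with left and right multiplication by unitary matrices over $\mathbb F$, and these act irreducibly. For the second, $I,P_0,\dots,P_l$ is an orthogonal basis whose elements have square $I$. A direct sum of blocks is therefore balanced exactly when all the blocks have the same value of $\sigma$.

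The exponent $q$ is even exactly when $2\sigma$ is an integer. For $\R$, $\C$, $\mathbb H$ and the second type, the values of $2\sigma$ are respectively
$$
\frac{r+1}k,\qquad\frac rk,\qquad\frac{2r-1}{2k},\qquad\frac{l+2}{k\,\delta(l)} .
$$
The first two give (a) and (b), and the third is never an integer. The fourth can be an integer only for $l=1,2,6$. The cases $l=1,2$ are the real and complex cases with $r=2$, while $l=6$ forces $k=1$ and gives (c).
\end{proof}

\end{document}
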